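\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Name}{\mathrm{Names}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\eps}{\varepsilon}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[de]{Remark}
\newtheorem{question}[de]{Question}

\title{Boundary amenability of free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{flushright}
\emph{If names be not correct, language is not in accordance with the truth of things.}

Confucius
\end{flushright}

\begin{abstract}
We show that free Burnside groups of sufficiently large odd exponent are boundary amenable, and in fact bi-exact. The same is true of $H/H^n$ when $H$ is a non-elementary torsion-free hyperbolic group and $n$ is a large odd integer. It follows that these groups embed coarsely in a Hilbert space and that their von Neumann algebras are solid.
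\end{abstract}

\tableofcontents

\section{Introduction}

A countable group is boundary amenable when it has an action on a compact space that behaves like an action of an amenable group. The property is equivalent to exactness of the reduced $C^*$-algebra and, for finitely generated groups, to Yu's Property A \cite{Yu,HR,Oza00}. We refer to \cite{BO,OzaICM} for background.

\begin{de}[Boundary amenability]
A countable group $\Gamma$ is \emph{boundary amenable} if it acts by homeomorphisms on a nonempty compact Hausdorff space $X$ that admits continuous maps $\mu_i:X\to\Prob(\Gamma)$, $i\in\mathbb N$, with
$$\lim_{i\to\infty}\ \sup_{x\in X}\|\mu_i(\gamma x)-\gamma\mu_i(x)\|_1=0\qquad\text{for every }\gamma\in\Gamma.$$
\end{de}

Examples include hyperbolic groups \cite{Ada}, groups that are hyperbolic relative to boundary amenable subgroups \cite{Oza06}, linear groups \cite{GHW}, mapping class groups \cite{Kid,Ham} and, by a theorem of Bestvina, Guirardel and Horbez \cite{BGH}, the groups $\Out(F_N)$. The standard counterexamples are the monsters of Gromov \cite{Gro,AD} and Osajda \cite{Osa}, which are direct limits of hyperbolic groups.

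This paper is about the oldest such limits. The \emph{free Burnside group} $B(m,n)$ is the quotient of the free group $F_m$ by all $n$-th powers. For $m\ge2$ and $n$ large and odd, it is infinite by Novikov and Adian \cite{NA} and non-amenable by Adian \cite{Adi82}. Free Burnside groups appear next to $\Out(F_N)$ in Ozawa's 2006 list of groups whose exactness was unknown \cite{OzaICM}, and to our knowledge the question has remained open. We answer it for large odd exponents. For a group $H$, we write $H^n$ for the subgroup generated by all $n$-th powers.

\begin{theo}[see Corollary \ref{cor-burnside}]\label{intro-main}
Let $H$ be a non-elementary torsion-free hyperbolic group. There exists $n_0$ such that $H/H^n$ is boundary amenable for every odd $n\ge n_0$.

In particular, free Burnside groups of sufficiently large odd exponent are boundary amenable.
\end{theo}

The proof gives more. Following \cite[Chapter 15]{BO}, a group $\Gamma$ is \emph{bi-exact} if it is boundary amenable and there is a map $\mu:\Gamma\to\Prob(\Gamma)$ such that, for all $s,t\in\Gamma$,
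$$\|\mu(sgt)-s\mu(g)\|_1\to0\quad\text{as }g\text{ leaves every finite set}.$$

\begin{theo}[see Theorem \ref{thm-biexact} and Corollary \ref{cor-solid}]\label{intro-biexact}
The groups in Theorem~\ref{intro-main} are bi-exact.
\end{theo}

Among infinitely presented groups, the closest earlier results that we know concern classical small cancellation. Sledd proved that finitely generated $C'(1/6)$-groups have finite Assouad--Nagata dimension \cite{Sle}, and Oyakawa proved bi-exactness under the condition $C'(1/33)$ \cite{Oya}. Burnside presentations satisfy no such condition: a relator can contain half of a shorter one, which contains half of a still shorter one, and so on. Bounded exponent is not enough by itself either, since Coulon and Gruber constructed finitely generated groups of bounded exponent that contain expanders \cite{CG}.

We make no attempt to estimate $n_0$, and we prove nothing about even exponents.

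\paragraph*{Applications.} By \cite{Yu,HR,Hig}, Theorem \ref{intro-main} has the following consequence.

\begin{cor}\label{intro-cor}
The groups in Theorem~\ref{intro-main} embed coarsely in a Hilbert space and satisfy the coarse Baum--Connes conjecture. All their subgroups satisfy the Novikov conjecture.
\end{cor}

Recall that a finite von Neumann algebra is \emph{solid} if each of its diffuse von Neumann subalgebras has amenable relative commutant. Theorem \ref{intro-biexact} and Ozawa's theorem \cite{Oza04} give the next statement.

\begin{cor}[see Corollary \ref{cor-solid}]
For $m\ge2$ and $n$ odd and sufficiently large, the von Neumann algebra of $B(m,n)$ is a solid, prime $\mathrm{II}_1$ factor.
\end{cor}

\paragraph*{Limits of towers.} A torsion group has no loxodromic element in any action on a hyperbolic space, so the geometry has to come from approximating groups. Delzant and Gromov \cite{DG} and Coulon \cite{Cou} describe $H/H^n$ as the limit of a sequence
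$$H=G_0\to G_1\to G_2\to\cdots,$$
where $G_k$ acts on a $\delta$-hyperbolic space $X_k$, with $\delta$ independent of $k$. The space $X_{k+1}$ is obtained from $X_k$ by shrinking the metric by a fixed factor $\lambda$, attaching cones, and taking a quotient. We collect the features that we use under the name of a \emph{tower} (Definition \ref{de-tower}). Their construction is the only input from Burnside theory in the proofs of Theorems \ref{intro-main} and \ref{intro-biexact}, which are both proved for limits of towers.

\paragraph*{On the proof.} The argument has a loose parallel in \cite{BGH}, whose terminology we borrow. There, folding paths towards a given tree are sorted into classes, and paths in one class factor through exactly the same trees, rather than merely staying close. The classes receive invariant \emph{names}, a finite width statement produces finite sets, and the uniform measures on these sets are averaged over a parameter. In the curve graph, finite width goes back to Bowditch \cite{Bow}, and it was used for related purposes by Bell and Fujiwara \cite{BF} and by Kida \cite{Kid}.

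In $X_k$, geodesics with nearby endpoints stay $2\delta$-close. This alone is of no use to us. A generator of $G_k$ moves the base point by at most $\lambda^k$, and the averaging argument produces an error of about
$$\lambda^k\log(\text{number of points over which one averages}).$$
A ball of radius $\delta$ contains the orbit of a word ball of radius about $\lambda^{-k}$, so averaging over all orbit points near a geodesic does not make the error small.

\paragraph*{The factorization lemma and names.} We therefore follow a segment of $X_{k+1}$ down the tower. If an endpoint lies deep in a cone, we name the segment by one of a bounded number of points attached to that cone. Otherwise we lift it to $X_k$, where it becomes very long, and keep only a short piece in the middle. Lemma \ref{factorization} says that, for segments with nearby endpoints, these pieces factor through a bounded number of small balls. Repeating the operation leads to exact points, and gives our key statement.

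\begin{prop}[see Proposition \ref{names}]
There are constants $\ell,\eta,W$ and, for every $k$, an equivariant way of assigning to each pair of points at distance $\ell$ in $X_k$ a nonempty set of nearby points, called its names, with the following property. If $A,B\subseteq X_k$ have diameter at most $\eta$, then the pairs in $A\times B$ have at most $W^{k+1}$ names in total.
\end{prop}

The width is not bounded independently of $k$, but only its logarithm matters. The error at level $k$ becomes $O(k\lambda^k)$, which is summable.

\paragraph*{The inductive argument.} Names decompose $G_{k+1}$, with a small error, into pieces that lift to $G_k$. Each piece is then decomposed using names in $X_k$, and so on down to a fixed level $j$. The errors add up to the tail of a convergent series, while the diameter of the final pieces depends only on $j$. Gluing partitions of unity in this way is a familiar device, used for instance by Dadarlat and Guentner \cite{DaGu}.

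\paragraph*{Structure of the paper.} Section \ref{sec-back} contains the background and the definition of a tower. The factorization lemma and the construction of names are in Section \ref{sec-names}. In Section \ref{sec-measures} we turn names into probability measures. Theorem \ref{intro-main} is proved in Section \ref{sec-main}. Section \ref{sec-complements} deals with bi-exactness and ends with two questions.

\section{Background}\label{sec-back}

\subsection{Boundary amenability}

For a set $I$, we view $\Prob(I)$ as the set of nonnegative vectors of norm one in $\ell^1(I)$, and we write $\|\cdot\|$ for the $\ell^1$-norm. We will often use the inequality
\begin{equation}\label{eq-mix}
\|\alpha\nu-\beta\nu'\|\le|\alpha-\beta|+\min(\alpha,\beta)\,\|\nu-\nu'\|\qquad(\alpha,\beta\ge0,\ \ \nu,\nu'\in\Prob(I)).
\end{equation}
Groups with a given finite generating set carry their left-invariant word metric.

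\begin{prop}[Higson--Roe \cite{HR}]\label{prop-A}
Let $\Gamma$ be a group with a finite symmetric generating set $\Sigma$. Then $\Gamma$ is boundary amenable if and only if for every $\eps>0$ there exist $S\ge0$ and $\mu:\Gamma\to\Prob(\Gamma)$ such that, for all $g\in\Gamma$ and $s\in\Sigma$, the measure $\mu(g)$ is supported in the ball of radius $S$ about $g$ and $\|\mu(g)-\mu(gs)\|\le\eps$.
\end{prop}

Boundary amenability and bi-exactness both pass to subgroups \cite{BO}.

\subsection{Hyperbolic spaces}

A geodesic space is \emph{$\delta$-hyperbolic} if each side of each geodesic triangle lies in the closed $\delta$-neighborhood of the other two. We need only one consequence.

\begin{lemma}\label{quadrilateral}
Let $[x,y]$ and $[x',y']$ be geodesics in a $\delta$-hyperbolic space, with $d(x,x')\le r$ and $d(y,y')\le r$. If $p\in[x',y']$ is at distance more than $r+2\delta$ from both $x'$ and $y'$, then $p$ is within $2\delta$ of $[x,y]$.
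\end{lemma}

\begin{proof}
The point $p$ is within $2\delta$ of $[x',x]\cup[x,y]\cup[y,y']$. The hypothesis excludes the first and last of these sides.
\end{proof}

\subsection{Towers}

\begin{de}[Tower]\label{de-tower}
Let $\delta\ge1$, $R,\rho>0$, $0<\lambda<1$ and $N\in\mathbb N$. A \emph{tower} with parameters $(\delta,R,\rho,\lambda,N)$ consists of the following data for every $k\ge0$:
\begin{itemize}
\item a group $G_k$ acting by isometries on a $\delta$-hyperbolic geodesic space $(X_k,d_k)$,
\item an epimorphism $G_k\to G_{k+1}$, whose kernel is denoted by $K_k$,
\item a map $\zeta_k:X_k\to X_{k+1}$ which is equivariant for this epimorphism.
\end{itemize}
They are subject to three conditions.
\begin{enumerate}
\item[(T1)] The space $X_0$ is the Cayley graph of $G_0$ for a finite symmetric generating set $\Sigma$, and its edges have a common length, at most $1$. For all $k$, $x\in X_k$ and $r\ge 0$, only finitely many $g\in G_k$ satisfy $d_k(x,gx)\le r$.
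\item[(T2)] There is a second $G_k$-invariant metric $\dot d_k$ on $X_k$ such that, for all $x,y\in X_k$,
\begin{enumerate}
\item[(a)] $d_{k+1}(\zeta_kx,\zeta_ky)=\inf_{\kappa\in K_k}\dot d_k(x,\kappa y)$;
\item[(b)] $\dot d_k(x,y)\le\lambda d_k(x,y)$, and if $\dot d_k(x,y)<R$ then $\lambda d_k(x,y)\le\pi\sinh\big(\dot d_k(x,y)/2\big)$;
\item[(c)] $\dot d_k(x,\kappa x)\ge R$ for every $\kappa\in K_k\setminus\{1\}$.
\end{enumerate}
\item[(T3)] The \emph{depth} $\dep(a):=d_{k+1}(a,\zeta_k(X_k))$ of every $a\in X_{k+1}$ is at most $\rho$. The points of positive depth are partitioned, in a $G_{k+1}$-invariant way, into subsets called \emph{cones}. To each cone $C$ is equivariantly associated a set $Z(C)\subseteq X_{k+1}$ of at most $N$ points. Moreover,
\begin{enumerate}
\item[(a)] $d_{k+1}(a,Z(C))\le\dep(a)+1$ for all $a\in C$;
\item[(b)] $d_{k+1}(a,a')\ge\dep(a)+\dep(a')$ whenever $a$ and $a'$ lie in different cones.
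\end{enumerate}
\end{enumerate}
The \emph{limit} of the tower is the direct limit of the groups $G_k$.
\end{de}

By convention, all points of $X_0$ have depth $0$. By (T2), the maps $\zeta_k$ are $\lambda$-Lipschitz.

\paragraph*{The construction of Delzant--Gromov and Coulon.} We now state the output of the iterated small cancellation construction of \cite{DG}, in the version worked out in \cite{Cou}. It is the combination of the small cancellation theorem and the induction lemma of \cite{Cou}.

\begin{theo}[Delzant--Gromov \cite{DG}, Coulon \cite{Cou}]\label{DGC}
There are universal constants $\delta\ge1$, $c>0$ and $\rho_0>0$ with the following property. Let $H$ be a non-elementary torsion-free hyperbolic group, let $\rho\ge\rho_0$ and let $\lambda_0\in(0,1)$. For every sufficiently large odd integer $n$, there exist $\lambda\in(0,\lambda_0]$ and a sequence $(G_k,X_k)_{k\ge0}$ as follows.
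\begin{enumerate}
\item One has $G_0=H$, and $X_0$ is a Cayley graph of $H$, rescaled so that its edges have length at most $1$. Each $G_k$ acts properly and cocompactly on the proper geodesic $\delta$-hyperbolic space $X_k$, and its elementary subgroups are cyclic.
\item There is a conjugacy-invariant set $P_k\subseteq G_k$ of loxodromic elements, which are not proper powers and have translation length at most $c$, such that $G_{k+1}=G_k/K_k$ with $K_k=\langle h^n\mid h\in P_k\rangle$. The direct limit of the groups $G_k$ is $H/H^n$.
\item Each $h\in P_k$ has a \emph{cylinder} $Y_h\subseteq X_k$. It depends only, and equivariantly, on the pair of fixed points of $h$ at infinity, and it lies at Hausdorff distance at most $c$ from any geodesic line joining them. Let $(\dot X_k,\dot d_k)$ be the length space obtained from $(X_k,\lambda d_k)$ by attaching a hyperbolic cone of radius $\rho$ along each cylinder. Then $X_{k+1}=\dot X_k/K_k$, with the quotient metric.
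\item For $x,y\in X_k$, one has $\dot d_k(x,y)\le\lambda d_k(x,y)$. If $\dot d_k(x,y)<2\rho$, then also $\lambda d_k(x,y)\le\pi\sinh(\dot d_k(x,y)/2)$.
\item For $x\in X_k$ and $\kappa\in K_k\setminus\{1\}$, one has $\dot d_k(x,\kappa x)\ge\rho/10$.
\end{enumerate}
\end{theo}

\begin{rk}
It matters to us that $\rho$ can be taken large while $\delta$ stays fixed. In \cite{Cou} the induction is run with the radius $\rho_0$ supplied by the small cancellation theorem. That theorem holds for every radius $\rho\ge\rho_0$, with a hyperbolicity constant for the quotient that does not depend on $\rho$. It therefore remains true when $\rho_0$ is replaced by any larger number. The rescaling factor and the exponent are chosen after the radius, and the rescaling factor tends to $0$ as the lower bound imposed on the exponent tends to infinity.
\end{rk}

\begin{cor}\label{burnside-tower}
Let $\delta$ be as in Theorem \ref{DGC}, let $H$ be a non-elementary torsion-free hyperbolic group, and let $R>0$. For every sufficiently large odd $n$, the group $H/H^n$ is the limit of a tower with parameters $(\delta,R,\rho,\lambda,n)$ satisfying $\lambda(\rho+R)\le1$.
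\end{cor}

\begin{proof}
Let $h\in P_k$ and $z\in Y_h$. The cylinder $Y_h$ is uniformly close to a geodesic line, and $h$ moves its points by a uniformly bounded amount. So $\langle h\rangle z$ is $c'$-dense in $Y_h$ for $d_k$, where $c'$ depends only on $c$ and $\delta$.

Apply Theorem \ref{DGC} with $\rho=\max(\rho_0,10R)$, and with $\lambda_0$ so small that $\lambda_0(\rho+R)\le1$ and $\lambda_0c'\le1$. Let $\zeta_k$ be the composition $X_k\subseteq\dot X_k\to X_{k+1}$. Conditions (T1) and (T2) are then part of the statement.

We check (T3). The cones of $X_{k+1}$ are the images of the open cones of $\dot X_k$, by which we mean the attached cones with their bases removed. All depths are at most $\rho$. A path in $\dot X_k$ that leaves the open cone over $Y_h$ must meet $Y_h$. This gives (T3b), and shows that the depth of a point of this cone is its distance to $Y_h$.

The stabilizer of $Y_h$ is elementary, hence cyclic, hence equal to $\langle h\rangle$. We can therefore choose one $\langle h\rangle$-orbit in each cylinder $Y_h$, in a $G_k$-equivariant way. If $C$ is the image of the open cone over $Y_h$, let $Z(C)$ be the image of this orbit. It has at most $n$ points because $h^n\in K_k$. Finally, (T3a) holds because $\lambda c'\le1$.
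\end{proof}

\section{The factorization lemma and names}\label{sec-names}

Given $\delta\ge1$, we set
$$\eta=12\delta,\qquad E=\pi\sinh(3\eta),\qquad\ell=10E,\qquad L=2\pi\sinh\ell.$$
These numbers depend only on $\delta$. They satisfy $E\ge9\eta$ and $L\ge6\ell$.

\begin{de}
A tower with parameters $(\delta,R,\rho,\lambda,N)$ is \emph{admissible} if $R\ge10L$ and $\lambda(\rho+R)\le1$.
\end{de}

For the rest of the paper we fix an admissible tower, with limit $G$. Note that $\lambda\le1/10$. We write $\zeta$ for $\zeta_k$ when the level is clear.

\subsection{Segments and their cores}

A \emph{segment of level $k$} is a pair $(a,b)\in X_k\times X_k$ with $d_k(a,b)=\ell$. A point is \emph{deep} if its depth is greater than $\eta$. A segment is \emph{shallow} if neither endpoint is deep.

Let $(a,b)$ be a shallow segment of level $k+1$. A \emph{lift} of $(a,b)$ is a pair $(u,v)\in X_k\times X_k$ such that
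$$d_{k+1}(\zeta u,a)\le2\eta,\qquad d_{k+1}(\zeta v,b)\le2\eta,\qquad\dot d_k(u,v)\le\ell+5\eta.$$

\begin{lemma}\label{lifts}
Every shallow segment of level $k+1$ has a lift. Every lift $(u,v)$ satisfies
$$9E\le\lambda d_k(u,v)\le L/2.$$
\end{lemma}

\begin{proof}
As $a$ and $b$ are not deep, there are points $u,v$ satisfying the first two conditions. Then $d_{k+1}(\zeta u,\zeta v)\le\ell+4\eta$. By (T2a), the third condition holds after translating $v$ by an element of $K_k$.

For any lift, we have $\lambda d_k(u,v)\ge d_{k+1}(\zeta u,\zeta v)\ge\ell-4\eta\ge9E$. Since $\ell+5\eta\le2\ell<R$, condition (T2b) gives $\lambda d_k(u,v)\le\pi\sinh\ell=L/2$.
\end{proof}

In particular $d_k(u,v)\ge90E>\ell$, so the following definition makes sense.

\begin{de}[Core]
Let $(a,b)$ be a shallow segment of level $k+1$. A \emph{core} of $(a,b)$ is a segment $(p,q)$ of level $k$ obtained as follows: choose a lift $(u,v)$, choose a geodesic from $u$ to $v$ in $(X_k,d_k)$, and let $p,q$ be the endpoints of its middle subarc of length $\ell$.
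\end{de}

The set of cores of $(a,b)$ is nonempty and $K_k$-invariant. Put $M=\lceil L/(2\lambda)\rceil+1$.

\begin{lemma}[Factorization lemma]\label{factorization}
Let $A,B\subseteq X_{k+1}$ be subsets of diameter at most $\eta$. There are $M$ balls of radius $3\delta$ in $X_k$ with the following property: every core of every shallow segment in $A\times B$ has a $K_k$-translate whose two endpoints lie in the union of these balls.
\end{lemma}

\begin{proof}
We may assume that $A\times B$ contains a shallow segment. Fix a lift $(u_0,v_0)$ of one of them, and a geodesic $\gamma$ from $u_0$ to $v_0$ in $X_k$. By Lemma \ref{lifts}, there are $M$ points of $\gamma$ such that every point of $\gamma$ is within $1\le\delta$ of one of them. We take the balls of radius $3\delta$ about these points.

Let $(p,q)$ be a core of a shallow segment in $A\times B$, coming from a lift $(u,v)$. Then
$$d_{k+1}(\zeta u,\zeta u_0)\le5\eta\qquad\text{and}\qquad d_{k+1}(\zeta v,\zeta v_0)\le5\eta.$$
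By (T2a), after translating $u,v,p,q$ by a common element of $K_k$, we may assume that $\dot d_k(u,u_0)\le6\eta$. There is also $\kappa\in K_k$ with $\dot d_k(\kappa v,v_0)\le6\eta$. Going from $v$ to $\kappa v$ through $u$, $u_0$ and $v_0$, we find
$$\dot d_k(v,\kappa v)\le2(\ell+5\eta)+12\eta\le3\ell<R.$$
Hence $\kappa=1$ by (T2c). Now (T2b) gives
$$d_k(u,u_0)\le E/\lambda\qquad\text{and}\qquad d_k(v,v_0)\le E/\lambda.$$

By Lemma \ref{lifts} and the inequality $\ell=10E\le E/\lambda$, the distance from $p$ or $q$ to either of $u,v$ is at least
$$\frac{d_k(u,v)-\ell}{2}\ge\frac{4E}{\lambda}>\frac E\lambda+2\delta.$$
By Lemma \ref{quadrilateral}, the points $p$ and $q$ are within $2\delta$ of $\gamma$. So they lie in the union of our balls.
\end{proof}

\subsection{Names}

\begin{de}[Names of a segment]\label{de-names}
To every segment $(a,b)$ of level $k$ we associate a set $\Name_k(a,b)\subseteq X_k$, by induction on $k$. At level $0$, it is the set of vertices of $X_0$ at distance at most $1$ from $a$. At level $k+1$ there are three cases.
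\begin{enumerate}[(i)]
\item If $a$ is deep and lies in the cone $C$, then
$$\Name_{k+1}(a,b)=\{z\in Z(C)\mid d_{k+1}(a,z)\le\dep(a)+1\}.$$
\item If $a$ is not deep, and $b$ is deep and lies in the cone $C$, then
$$\Name_{k+1}(a,b)=\{z\in Z(C)\mid d_{k+1}(b,z)\le\dep(b)+1\}.$$
\item If $(a,b)$ is shallow, then
$$\Name_{k+1}(a,b)=\bigcup_{(p,q)\text{ core of }(a,b)}\zeta\big(\Name_k(p,q)\big).$$
\end{enumerate}
\end{de}

\begin{prop}\label{names}
There is a constant $W\ge3$ such that the following hold for every $k\ge0$.
\begin{enumerate}
\item The sets $\Name_k(a,b)$ are nonempty, and $\Name_k(ga,gb)=g\,\Name_k(a,b)$ for all $g\in G_k$.
\item Every $m\in\Name_k(a,b)$ satisfies $d_k(a,m)\le\dep(a)+L$.
\item \emph{(Finite width.)} If $A,B\subseteq X_k$ have diameter at most $\eta$, then the union of the sets $\Name_k(a,b)$, over all segments $(a,b)\in A\times B$, has at most $W^{k+1}$ elements.
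\end{enumerate}
\end{prop}

\begin{proof}
Let $W_0\ge1$ bound the number of vertices in a ball of radius $\eta+1$ in $X_0$, and set $W=W_0+2N+M^2$. The three assertions hold for $k=0$. We assume them at level $k$ and prove them at level $k+1$.

\smallskip
\noindent\textbf{Assertion 1.} Nonemptiness follows from (T3a) in cases (i) and (ii), and from Lemma \ref{lifts} and the induction hypothesis in case (iii). For equivariance, let $g\in G_{k+1}$ and let $\tilde g\in G_k$ be a preimage. Depths, cones and the sets $Z(C)$ are preserved by $g$. Moreover $\tilde g$ sends the cores of $(a,b)$ bijectively to the cores of $(ga,gb)$. The assertion follows.

\smallskip
\noindent\textbf{Assertion 2.} Case (i) is immediate. In case (ii), we have $\dep(b)\le\dep(a)+\ell$, so
$$d_{k+1}(a,m)\le\ell+\dep(b)+1\le\dep(a)+2\ell+1\le\dep(a)+L.$$
In case (iii), write $m=\zeta m'$ with $m'\in\Name_k(p,q)$, where the core $(p,q)$ comes from a lift $(u,v)$. By induction $d_k(p,m')\le\rho+L$. Using Lemma \ref{lifts} and admissibility, we get
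$$d_{k+1}(a,m)\le2\eta+\lambda\big(d_k(u,v)+\rho+L\big)\le2\eta+L/2+1\le L.$$

\smallskip
\noindent\textbf{Assertion 3.} By (T3b), deep points of different cones are more than $2\eta$ apart. So all deep points of $A$ lie in a single cone, and likewise for $B$. Cases (i) and (ii) thus contribute at most $2N$ names.

Consider case (iii). By Assertion 1 at level $k$, and because $\zeta\circ\kappa=\zeta$ for $\kappa\in K_k$, the set $\zeta(\Name_k(p,q))$ does not change when $(p,q)$ is translated by an element of $K_k$. So we only need to consider cores whose endpoints lie in the $M$ balls given by Lemma \ref{factorization}. These balls have diameter at most $6\delta\le\eta$. By induction, each of the $M^2$ ordered pairs of balls accounts for at most $W^{k+1}$ names. The total is at most
$$2N+M^2W^{k+1}\le W^{k+2}.\qedhere$$
\end{proof}

\section{Probability measures associated to a pair of points}\label{sec-measures}

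A pair $(x,y)\in X_k\times X_k$ is \emph{long} if $d_k(x,y)\ge2\ell$. For a long pair and $t\in[0,2]$, we define
$$\mathcal S_t(x,y)=\bigcup\Name_k(x',b').$$
The union runs over all $x',y'\in X_k$ with $d_k(x,x')\le t$ and $d_k(y,y')\le t$, and over all points $b'$ at distance $\ell$ from $x'$ on some geodesic from $x'$ to $y'$. The sets $\mathcal S_t(x,y)$ are nonempty, increase with $t$, and depend equivariantly on $(x,y)$.

\begin{lemma}\label{width}
For every long pair $(x,y)$ in $X_k$, one has $|\mathcal S_2(x,y)|\le W^{k+1}$.
\end{lemma}

\begin{proof}
Fix a geodesic $[x,y]$, and let $b$ be its point at distance $\ell$ from $x$. Let $x',y',b'$ be as in the definition of $\mathcal S_2(x,y)$. The distances from $b'$ to $x'$ and to $y'$ are at least $\ell-4>2+2\delta$. By Lemma \ref{quadrilateral}, $b'$ is within $2\delta$ of a point $z\in[x,y]$. Then $|d_k(x,z)-\ell|\le2+2\delta$, and hence $d_k(b,b')\le2+4\delta\le6\delta$.

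We conclude by applying Proposition \ref{names} to the ball of radius $2$ about $x$ and the ball of radius $6\delta$ about $b$.
\end{proof}

Write $\mathbf u(F)$ for the uniform probability measure on a nonempty finite set $F$. We set
$$\nu_k(x,y)=\int_0^1\mathbf u\big(\mathcal S_t(x,y)\big)\,dt\ \in\Prob(X_k).$$
The integrand takes finitely many values, each on an interval. The first estimate below is the usual telescoping argument for nested sets; compare \cite{Oza12,SW}.

\begin{prop}\label{measures}
The map $\nu_k$ is $G_k$-equivariant and has the following properties.
\begin{enumerate}
\item For all long pairs $(x,y)$ and $(x',y')$ in $X_k$,
$$\|\nu_k(x,y)-\nu_k(x',y')\|\le6(k+1)\log W\cdot\max\{d_k(x,x'),d_k(y,y')\}.$$
\item If $\dep(x)=0$, then $\nu_k(x,y)$ is supported in the ball of radius $L+2$ about $x$.
\end{enumerate}
\end{prop}

\begin{proof}
Equivariance is clear. For the second property, a point $x'$ within $1$ of $x$ has depth at most $1$. By Proposition \ref{names}, the names of segments starting at $x'$ are within $L+1$ of $x'$.

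For the first property, let $r$ be the maximum on the right-hand side. The left-hand side is at most $2$ and $\log W\ge1$, so we may assume $r\le1/2$. Write $\mathcal S_t=\mathcal S_t(x,y)$ and $\mathcal S'_t=\mathcal S_t(x',y')$. For $t\in[0,1]$, the triangle inequality gives
$$\mathcal S_t\subseteq\mathcal S_{t+r}\qquad\text{and}\qquad\mathcal S'_t\subseteq\mathcal S_{t+r}\subseteq\mathcal S'_{t+2r}.$$
If $F\subseteq F'$ are nonempty finite sets, then
$$\|\mathbf u(F)-\mathbf u(F')\|=2\Big(1-\frac{|F|}{|F'|}\Big)\le2\log\frac{|F'|}{|F|}.$$
Comparing both $\mathbf u(\mathcal S_t)$ and $\mathbf u(\mathcal S'_t)$ with $\mathbf u(\mathcal S_{t+r})$, we obtain
$$\|\mathbf u(\mathcal S_t)-\mathbf u(\mathcal S'_t)\|\le2\log\frac{|\mathcal S_{t+r}|}{|\mathcal S_t|}+2\log\frac{|\mathcal S'_{t+2r}|}{|\mathcal S'_t|}.$$
By Lemma \ref{width}, the functions $t\mapsto\log|\mathcal S_t|$ and $t\mapsto\log|\mathcal S'_t|$ take values between $0$ and $(k+1)\log W$ on $[0,2]$. For any such function $f$ and any $r'\in[0,1]$,
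$$\int_0^1\big(f(t+r')-f(t)\big)\,dt=\int_1^{1+r'}f-\int_0^{r'}f\ \le\ r'(k+1)\log W.$$
Using this with $r'=r$ and $r'=2r$ gives the result.
\end{proof}

\section{Proof of the main theorem and applications}\label{sec-main}

We keep the letter $\Sigma$ for the image of the generating set in $G_k$ and in $G$. Let $o_0\in X_0$ be the identity vertex, and let $o_{k+1}=\zeta_k(o_k)$. All points of $G_k\cdot o_k$ have depth $0$, and
\begin{equation}\label{eq-gen}
d_k(go_k,gso_k)\le\lambda^k\qquad(g\in G_k,\ s\in\Sigma).
\end{equation}
We set
$$\eps_k=8(k+1)\lambda^k\log W.$$
The series $\sum_k\eps_k$ converges.

\subsection{Cutting one level into pieces that lift}

\begin{lemma}\label{cut}
For every $k\ge0$, there is a map $\omega_k:G_k\to\Prob(X_k)$ such that
\begin{enumerate}
\item $\|\omega_k(g)-\omega_k(gs)\|\le\eps_k$ for all $g\in G_k$ and $s\in\Sigma$;
\item for every $m\in X_k$, the set $U_m=\{g\in G_k\mid\omega_k(g)(m)>0\}$ is such that $U_m\cdot o_k$ has diameter at most $3L$.
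\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi(g)=\min\{1,\max\{0,d_k(go_k,o_k)-2\ell\}\}$, and put
$$\omega_k(g)=(1-\chi(g))\,\mathbf u(\{o_k\})+\chi(g)\,\nu_k(go_k,o_k).$$
The second term is taken to be zero when $\chi(g)=0$. When $\chi(g)>0$, the pair $(go_k,o_k)$ is long. By \eqref{eq-mix}, \eqref{eq-gen} and Proposition \ref{measures},
$$\|\omega_k(g)-\omega_k(gs)\|\le2\lambda^k+6(k+1)\lambda^k\log W\le\eps_k.$$
If $\chi(g)<1$, then $d_k(go_k,o_k)<2\ell+1\le L$. Together with Proposition \ref{measures}, this shows that $\omega_k(g)$ is supported within $L+2$ of $go_k$. So $U_m\cdot o_k$ has diameter at most $2L+4\le3L$.
\end{proof}

\begin{lemma}\label{section}
Let $U\subseteq G_{k+1}$ be such that $U\cdot o_{k+1}$ has diameter at most $3L$. The projection $G_k\to G_{k+1}$ has a section $\sigma:U\to G_k$ over $U$ such that $\sigma(gs)=\sigma(g)s$ whenever $s\in\Sigma$ and $g,gs\in U$.
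\end{lemma}

\begin{proof}
We may assume $U\neq\emptyset$. Fix $h\in G_k$ projecting into $U$. By (T2a), every $g\in U$ has a preimage $\sigma(g)$ with $\dot d_k(ho_k,\sigma(g)o_k)\le3L+1$.

Suppose that $g,gs\in U$, and write $\sigma(gs)=\kappa\,\sigma(g)s$ with $\kappa\in K_k$. Let $x=\sigma(g)so_k$. Then $\dot d_k(x,\sigma(g)o_k)\le1$ and $\kappa x=\sigma(gs)o_k$. Therefore
$$\dot d_k(x,\kappa x)\le1+2(3L+1)<R,$$
and $\kappa=1$ by (T2c).
\end{proof}

\subsection{The induction}

An \emph{$(\eps,S)$-partition} of $G_k$ is a map $\xi:G_k\to\Prob(I)$, for some set $I$, with two properties:
\begin{itemize}
\item $\|\xi(g)-\xi(gs)\|\le\eps$ for all $g\in G_k$ and $s\in\Sigma$;
\item if the supports of $\xi(g)$ and $\xi(g')$ intersect, then the word distance between $g$ and $g'$ is at most $S$.
\end{itemize}
The point of the next lemma is that $S$ does not increase.

\begin{lemma}\label{step}
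If $G_k$ has an $(\eps,S)$-partition, then $G_{k+1}$ has an $(\eps+\eps_{k+1},S)$-partition.
\end{lemma}

\begin{proof}
Let $\xi:G_k\to\Prob(I)$ be an $(\eps,S)$-partition. Let $\omega=\omega_{k+1}$ and the sets $U_m$ be given by Lemma \ref{cut}, and let $\sigma_m:U_m\to G_k$ be given by Lemma \ref{section}. Define $\xi':G_{k+1}\to\Prob(X_{k+1}\times I)$ by
$$\xi'(g)(m,i)=\omega(g)(m)\cdot\xi(\sigma_m(g))(i)\quad\text{if }g\in U_m,$$
and $\xi'(g)(m,i)=0$ otherwise.

Let $g\in G_{k+1}$ and $s\in\Sigma$. For $m\in X_{k+1}$, put $\alpha_m=\omega(g)(m)$ and $\beta_m=\omega(gs)(m)$. If both numbers are positive, then $\sigma_m(gs)=\sigma_m(g)s$. By \eqref{eq-mix}, the contribution of $\{m\}\times I$ to $\|\xi'(g)-\xi'(gs)\|$ is therefore at most
$$|\alpha_m-\beta_m|+\min(\alpha_m,\beta_m)\,\eps.$$
The same bound is clear if one of the two numbers vanishes. Summing over $m$ gives $\|\xi'(g)-\xi'(gs)\|\le\eps_{k+1}+\eps$.

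If $(m,i)$ lies in the supports of both $\xi'(g)$ and $\xi'(g')$, then $\sigma_m(g)$ and $\sigma_m(g')$ are at word distance at most $S$ in $G_k$. So are their images $g$ and $g'$ in $G_{k+1}$.
\end{proof}

\begin{theo}\label{thm-tower}
The limit of an admissible tower is boundary amenable.
\end{theo}

\begin{proof}
Let $\eps>0$, and choose $j$ with $\sum_{k\ge j}\eps_k\le\eps$. By (T1), only finitely many $g\in G_j$ satisfy $d_j(o_j,go_j)\le3L$. Let $S$ bound their word lengths. Then $\omega_j$ is an $(\eps_j,S)$-partition of $G_j$. By Lemma \ref{step}, every $G_k$ with $k\ge j$ has an $(\eps,S)$-partition $\xi_k:G_k\to\Prob(I_k)$.

For each $i\in I_k$ that lies in the support of some $\xi_k(g)$, choose one such $g$ and call it $c_k(i)$. For $h\in G_0$, let $h_k$ and $\bar h$ be its images in $G_k$ and in $G$. Let $\mu_k(h)\in\Prob(G)$ be the push-forward of $\xi_k(h_k)$ by $c_k$, followed by the projection $G_k\to G$. Then $\mu_k(h)$ is supported in the ball of radius $S$ about $\bar h$, and $\|\mu_k(h)-\mu_k(hs)\|\le\eps$ for $s\in\Sigma$.

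Balls in $G$ are finite and $G_0$ is countable. So, along a subsequence, $\mu_k(h)$ converges in norm to some $\mu(h)\in\Prob(G)$ for every $h\in G_0$. If $\bar h=\bar h'$, then $h_k=h'_k$ for all large $k$, and hence $\mu(h)=\mu(h')$. Thus $\mu$ descends to a map $G\to\Prob(G)$, which satisfies the conditions of Proposition \ref{prop-A}.
\end{proof}

\subsection{Periodic quotients of hyperbolic groups}

\begin{cor}\label{cor-burnside}
Let $H$ be a non-elementary torsion-free hyperbolic group. For every sufficiently large odd $n$, the group $H/H^n$ is the limit of an admissible tower, and is therefore boundary amenable.

Moreover, there exists $n_0$ such that $B(m,n)$ is boundary amenable for all $m\ge2$ and all odd $n\ge n_0$.
\end{cor}

\begin{proof}
The constant $\delta$ of Theorem \ref{DGC} is universal, and $L$ depends only on $\delta$. Corollary \ref{burnside-tower}, applied with $R=10L$, provides an admissible tower, and Theorem \ref{thm-tower} applies.

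Taking $H=F_2$ settles the case of $B(2,n)$. For odd $n\ge665$, every $B(m,n)$ embeds in $B(2,n)$ by a theorem of Shirvanyan \cite{Shi}. So $n_0$ can be chosen independently of $m$.
\end{proof}

\begin{rk}
Condition (T3) is where the shape of the relators enters. Burnside relators are circles, and their contribution to the width is the constant $N=n$. In the monsters of \cite{Gro,Osa,CG} the relators are graphs whose size is exponential in their girth. The logarithm of the width is then too large to be compensated by the rescaling, so the argument does not apply to them.
\end{rk}

\section{Complements}\label{sec-complements}

\subsection{Bi-exactness}

So far we have only moved the first point of a long pair. Proposition \ref{measures} also controls the second one, and the measures $\nu_k$ are equivariant. We now use these two facts.

\begin{theo}\label{thm-biexact}
The limit of an admissible tower is bi-exact.
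\end{theo}

For $h\in G_k$, write $|h|_k=d_k(o_k,ho_k)$. Let
$$D=\frac{R}{8\lambda}\qquad\text{and}\qquad B_k=\{h\in G_k\mid|h|_k\le2D\}.$$
Each $B_k$ is finite by (T1), and $D\ge R\ge10L$.

\begin{lemma}\label{inject}
The projection $G_k\to G$ is injective on $B_k$.
\end{lemma}

\begin{proof}
Suppose that two distinct elements $h,h'\in B_k$ have the same image in $G$. Let $j\ge k$ be the last level at which their images $h_j,h'_j\in G_j$ differ. Then $h'_j=\kappa h_j$ for some $\kappa\in K_j\setminus\{1\}$. But
$$\dot d_j(h_jo_j,\kappa h_jo_j)\le\lambda\,d_k(ho_k,h'o_k)\le4\lambda D=R/2,$$
which contradicts (T2c).
\end{proof}

\begin{lemma}\label{level}
Let $g\in G$ be outside the image of $B_0$. For some $k$, the element $g$ has a preimage $h\in G_k$ with $2\ell+1\le|h|_k\le D$.
\end{lemma}

\begin{proof}
The maps $\zeta_k$ are $\lambda$-Lipschitz. So, for large $k$, the element $g$ has a preimage $h\in G_k$ with $|h|_k\le D$. Take $k$ minimal with this property; then $k\ge1$.

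Suppose that $|h|_k<2\ell+1$. By (T2a), $h$ has a preimage $h'\in G_{k-1}$ with $\dot d_{k-1}(o_{k-1},h'o_{k-1})<2\ell+1$. By (T2b),
$$\lambda|h'|_{k-1}\le\pi\sinh(\ell+1/2)\le2\pi\sinh\ell=L\le R/8.$$
Hence $|h'|_{k-1}\le D$, contradicting the minimality of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-biexact}]
In view of Theorem \ref{thm-tower}, it remains to construct the map $\mu$ from the definition of bi-exactness.

Point stabilizers of $G_k$ in $X_k$ are finite. Choose a point $x$ in each orbit. For $h\in G_k$, send $hx$ to the image in $\Prob(G)$ of the uniform measure on $h\,\mathrm{Stab}(x)$. Extending linearly gives an equivariant map $\Phi_k:\Prob(X_k)\to\Prob(G)$ which does not increase distances.

Let $\theta:[0,\infty)\to[0,1]$ be a $1$-Lipschitz function that equals $1$ on $[2\ell+1,D]$ and vanishes outside $(2\ell,D+1)$. Let $g\in G$. If $g$ has a preimage $h\in B_k$, this preimage is unique by Lemma \ref{inject}, and we put
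$$f_k(g)=\theta(|h|_k)\,\Phi_k\big(\nu_k(o_k,ho_k)\big)\in\ell^1(G).$$
This is understood to be zero if $\theta(|h|_k)=0$; otherwise the pair $(o_k,ho_k)$ is long. If $g$ has no preimage in $B_k$, we put $f_k(g)=0$.

For fixed $g$, we have $f_k(g)=0$ for all large $k$, because the preimage of $g$ in $B_k$ then moves $o_k$ by less than $2\ell$. So $f(g)=\sum_kf_k(g)$ is a nonnegative element of $\ell^1(G)$. By Lemma \ref{level}, $\|f(g)\|\ge1$ for all $g$ outside a finite set.

\medskip
\noindent\textbf{Claim.} For all $s,t\in\Sigma\cup\{1\}$, all $g\in G$ and all $k\ge0$, one has $\|f_k(sgt)-sf_k(g)\|\le\eps_k$.

\smallskip
We may assume that one of the two terms is nonzero. Then one of $g$ and $sgt$ has a preimage in $G_k$ that moves $o_k$ by less than $D+1$. Multiplying on both sides by elements of $\Sigma\cup\{1\}$ changes $|\cdot|_k$ by at most $2\lambda^k$, and $D+3\le2D$. So both elements have preimages in $B_k$, and these are of the form $h$ and $sht$. In particular
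$$\big|\theta(|sht|_k)-\theta(|h|_k)\big|\le2\lambda^k.$$
If one of these two values of $\theta$ is zero, the claim follows. If both are positive, we use equivariance to write $s\,\nu_k(o_k,ho_k)=\nu_k(so_k,sho_k)$. By \eqref{eq-gen}, the pairs $(so_k,sho_k)$ and $(o_k,shto_k)$ are within $\lambda^k$ of each other in each coordinate. Proposition \ref{measures} and \eqref{eq-mix} then bound the norm by $2\lambda^k+6(k+1)\lambda^k\log W\le\eps_k$. This proves the claim.

\medskip
Now fix $j$. The sets $B_0,\dots,B_{j-1}$ are finite. So, for $g$ outside a finite subset of $G$, we have $f_k(g)=f_k(sgt)=0$ for all $k<j$. For such $g$, the claim gives
$$\|f(sgt)-sf(g)\|\le\sum_{k\ge j}\eps_k.$$
As $j$ is arbitrary, $\|f(sgt)-sf(g)\|\to0$ as $g\to\infty$.

Set $\mu(g)=f(g)/\|f(g)\|$ when $\|f(g)\|\ge1$, and define $\mu$ arbitrarily on the remaining finite set. Normalizing vectors of norm at least $1$ multiplies distances by at most $2$. Hence $\|\mu(sgt)-s\mu(g)\|\to0$ for all $s,t\in\Sigma\cup\{1\}$. The case of arbitrary $s,t\in G$ follows by induction on their word lengths.
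\end{proof}

\begin{cor}\label{cor-solid}
The groups in Corollary \ref{cor-burnside} are bi-exact, and their von Neumann algebras are solid. For $m\ge2$ and $n$ odd and sufficiently large, the von Neumann algebra of $B(m,n)$ is a prime $\mathrm{II}_1$ factor.
\end{cor}

\begin{proof}
Each of these groups is the limit of an admissible tower, or a subgroup of one. It is therefore bi-exact by Theorem \ref{thm-biexact}. The von Neumann algebra of a bi-exact group is solid \cite{Oza04}; see also \cite[Chapter 15]{BO}.

The group $B(m,n)$ is infinite and its nontrivial elements have finite centralizers \cite{Adi79}, so its von Neumann algebra is a $\mathrm{II}_1$ factor. This factor is non-amenable by \cite{Adi82}, and a non-amenable solid factor is prime.
\end{proof}

\subsection{Two questions}

\begin{question}
Are free Burnside groups of large even exponent boundary amenable? When $n$ is large and divisible by a high power of $2$, these groups are also limits of hyperbolic groups \cite{Iva,Cou18}. Their finite subgroups are more complicated, and we have not checked that the approximating sequence forms a tower in our sense.
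\end{question}

\begin{question}
Does $B(m,n)$ have finite asymptotic dimension for large odd $n$? Our argument makes the total error over all levels small. It does not bound the number of levels at which a given ball is cut, so it gives no bound on multiplicities.
\end{question}

\end{document}
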